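\documentclass{amsart}

\usepackage{amssymb}
\usepackage{array}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}

\numberwithin{equation}{section}

\newcommand{\cc}{{\mathbb C}}
\newcommand{\pp}{{\mathbb P}}
\newcommand{\zz}{{\mathbb Z}}
\newcommand{\Oo}{{\mathcal O}}
\newcommand{\Ee}{{\mathcal E}}
\newcommand{\Aa}{{\mathcal A}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\obs}{obs}

\begin{document}

\title[Mukai's inequality]{Mukai's inequality and the existence of stable vector bundles of higher rank on surfaces in $\pp^3$ and complete intersections}
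\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A stable sheaf of rank $r$ on a smooth surface of degree at least $4$ in $\pp^3$, or on a very general complete intersection surface with $p_g>0$, satisfies $2rc_2-(r-1)c_1^2\geq 2(r^2-1)$. The coefficient $2$ is optimal on each of these surfaces. If the determinant is the class of a smooth irreducible curve of genus $g$ and $r$ is large, then stable bundles exist exactly when $c_2\geq r+g-1$. On a very general quintic we find the threshold for determinant $\Oo(1)$ in every rank.
\end{abstract}

\maketitle

\section{Introduction}
\label{introduction}

Let $X\subset\pp^n_{\cc}$ be either an arbitrary smooth surface of degree at least $4$ in $\pp^3$, or a very general complete intersection surface with $p_g>0$. Put $H=\Oo_X(1)$. Stability means slope stability with respect to $H$. Let $M(r,L,c_2)$ denote the moduli space of stable bundles of rank $r$, determinant $L$ and second Chern class $c_2$. The discriminant of a sheaf $E$ of rank $r$ is
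$$
\Delta(E):=2rc_2(E)-(r-1)c_1(E)^2,
$$
and the expected dimension of the moduli space is $\Delta-(1+p_g)(r^2-1)$.

The moduli space is empty when $\Delta<0$, by Bogomolov's inequality \cite{Bogomolov}, and it is nonempty when $\Delta\gg0$ \cite{Artamkin,LiQin}. In between there is a range where stable bundles may exist although the expected dimension is negative. Mestrano and Simpson \cite{MS1,MS} described this range for $r=2$ and $L=H$ on a very general quintic. They showed that the moduli space is nonempty exactly for $c_2\geq4$, and is then irreducible.

Here we ask where stable bundles begin to exist when the rank and the degree of the surface are arbitrary. The first result is that they obey the same inequality as on a K3 surface.

\begin{theorem}
\label{main}
Every stable torsion-free sheaf $E$ of rank $r$ on $X$ satisfies
$$
\Delta(E)\;\geq\;2(r^2-1)+\dim\Ext^1(E,E).
$$
Equivalently, its space of obstructions has dimension at most $(p_g-1)(r^2-1)$.

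On each $X$ there are stable bundles with $r\to\infty$ and $\Delta/r^2\to2$. For these bundles both bounds are attained up to $O(r)$.
\end{theorem}

In large rank we can locate the threshold exactly.

\begin{theorem}
\label{threshold}
\leavevmode
\begin{enumerate}
\item Let $L=\Oo_X(C)$, where $C\subset X$ is a smooth irreducible curve of genus $g$. There is a number $r_0$ such that, for $r\geq r_0$, the moduli space $M(r,L,c_2)$ is nonempty if and only if $c_2\geq r+g-1$.
\item For $r\geq2$, the moduli space $M(r,\Oo_X,c_2)$ is empty when $c_2<2r$. For $r\gg0$ it is nonempty whenever $c_2\geq2r+K_X\cdot H$.
\end{enumerate}
\end{theorem}

For the quintic, with determinant $H$, no restriction on the rank is needed.

\begin{theorem}
\label{quintic}
Let $X\subset\pp^3$ be a smooth quintic with $\Pic(X)=\zz H$, for example a very general one, and let $r\geq2$. A stable torsion-free sheaf of rank $r$, determinant $H$ and second Chern class $c_2$ exists if and only if $c_2\geq\delta_r$, with $\delta_r$ as in Table \ref{deltatable}.
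\end{theorem}

\begin{table}[h]
\caption{\label{deltatable} The least value of $c_2$ on the quintic}
\begin{tabular}{|c|c|c|c|c|c|c|}
\hline
$r$ & $2$ & $3$ & $4$ & $5$ & $6$ & $\geq7$\\
\hline
$\delta_r$ & $4$ & $5$ & $8$ & $9$ & $10$ & $r+5$\\
\hline
\end{tabular}
\end{table}

Sharp forms of Bogomolov's inequality are classical on $\pp^2$, by Dr\'ezet and Le Potier \cite{DLP}, and on K3 surfaces, by Mukai \cite{Mukai} and Yoshioka \cite{Yoshioka}. On a K3 surface the inequality of Theorem \ref{main} is an equality. These results rest on the vanishing of the space of obstructions, which fails once $K_X$ is ample.

Douglas, Reinbacher and Yau \cite{DRY} asked whether, on a simply connected surface with $K_X$ ample, stable bundles having moduli satisfy $\Delta\geq r^2c_2(X)/12$. This was found to be false, see \cite{CostaMiroRoig,AnghelBuruiana}. Theorem \ref{main} identifies the correct coefficient for our surfaces. It is $2$, the value of $c_2(X)/12$ for a K3 surface, however large $K_X$ may be.

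For hypersurfaces, Schmidt and Sung \cite{SchmidtSung} obtained sharp bounds in rank two. In arbitrary rank, Koseki \cite{Koseki} improved Bogomolov's inequality by wall-crossing, following C.~Li's work on the quintic threefold \cite{Li}. His improvement tends to zero as the slope approaches an integer, and this is where the extremal bundles of Theorem \ref{main} lie. In Section \ref{fractional} we also strengthen his inequality at every non-integral slope. He raised the problem of extending it to complete intersections, and we do this for very general ones.

As for existence with $c_1=0$, Artamkin's sufficient condition \cite{Artamkin} is $c_2>(r+1)\max(1,p_g)$. Theorem \ref{threshold} shows that the true threshold is $2r+O(1)$. We do not determine the bounded term in this case, and we do not treat special complete intersections of codimension greater than one.

\medskip

\begin{center}
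{\large \em Outline of the proof}
\end{center}

By Serre duality, $\Ext^2(E,E)$ is dual to the space of maps $E\to E\otimes K_X$. The trace-free ones are the co-obstructions of \cite{MS1,MS}. We therefore need a sharp bound for the sections of a twist of the semistable bundle $\End(E)$. We prove that for any semistable sheaf $G$ of slope zero,
\begin{equation}
\label{outline}
h^0(G(t))-h^0(G(t-1))\leq\rk(G)\big(h^0(\Oo_X(t))-h^0(\Oo_X(t-1))\big).
\end{equation}
It matters that this holds for each difference separately. The bundle $\End(E)$ has one section, whereas the trivial bundle of the same rank has $r^2$. By \eqref{outline}, this deficit of $r^2-1$ is never made up in a higher twist. It enters the Euler characteristic twice, once through $H^0$ and once through $H^2$, and this gives the term $2(r^2-1)$.

To prove \eqref{outline} we use a finite linear projection $\pi:X\to\pp^2$, as in the Le Potier--Simpson estimate \cite{Simpson}. The left side is bounded in terms of the rank and degree of a subsheaf of $\pi_*G$. For a hypersurface, the pull-back of $\pi_*G$ to the Galois closure of $\pi$ has a filtration given by Newton's interpolation polynomials. Its graded pieces are semistable, with the same slopes as the summands of $\pi_*\Oo_X$. This gives the required bound on subsheaves. The argument also applies to complete intersections whose equations have separated variables, and Langton's theorem carries the bound over to very general ones. For smooth plane curves, a related bound on sections was obtained by Feyzbakhsh and Li \cite{FeyzbakhshLi} using wall-crossing.

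For Theorem \ref{threshold}(1), the same estimate shows that a sheaf at or below the threshold has nearly $r$ sections. The sections of $E\otimes K_X$ then come from a subsheaf which is a direct sum of a trivial bundle and a sheaf of bounded rank. For large $r$, stability forces that subsheaf to have no positive slopes, and the exact lower bound follows. Bundles attaining it are constructed by elementary transformation. On the quintic only two exceptional cases survive in small rank, and the Cayley--Bacharach theorem handles them.

\section{Preliminary facts}

Let $(d_1,\ldots,d_c)$ be the type of $X$, where $c=n-2$ and $d_i\geq2$. Put
$$
d:=H^2=d_1\cdots d_c,\qquad k:=\sum(d_i-1)-3\geq0 .
$$
Then $K_X=\Oo_X(k)$, $\chi(\Oo_X)=1+p_g$, and $H^1(\Oo_X(t))=0$ for all $t$.

The degree of a coherent sheaf is the integer $\deg E=c_1(E)\cdot H$. We normalize the slope as $\mu(E)=\deg E/(d\rk E)$, so that $\mu(\Oo_X(1))=1$. The largest slope of a subsheaf of a torsion-free sheaf $E$ is written $\mu_{\max}(E)$. Semistable sheaves are understood to be torsion-free. We use the following standard results.

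\begin{itemize}
\item A tensor product of semistable bundles is semistable \cite[Theorem 3.1.4]{HL}.
\item Under a finite surjective morphism of normal projective varieties over $\cc$, a semistable bundle pulls back to a bundle which is semistable for the pulled-back polarization \cite[Lemma 3.2.2]{HL}.
\item (Langton) A flat family of two-dimensional sheaves on $\pp^n$ over $\cc[[z]]$, with slope semistable generic fiber, has a subsheaf with the same generic fiber whose special fiber is slope semistable modulo a subsheaf of finite length \cite{Langton}, \cite[Theorem 2.B.1]{HL}.
\end{itemize}

The space of obstructions $\obs(E)$ is the kernel of the surjective trace map $\Ext^2(E,E)\to H^2(\Oo_X)$. Riemann--Roch gives
\begin{equation}
\label{chiEE}
\chi(E,E)=r^2(1+p_g)-\Delta(E).
\end{equation}

For a line bundle $L$, define $g(L)$ by $2g(L)-2=L^2+L\cdot K_X$. If $E$ has rank $r$ and determinant $L$, then $\chi(E(k))=r(1+p_g)+g(L)-1-c_2(E)$. If moreover $E$ is semistable of positive degree, then $H^2(E(k))=\Hom(E,\Oo_X)^*=0$. Hence
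\begin{equation}
\label{basic}
c_2(E)\;\geq\;r+g(L)-1+\big(rp_g-h^0(E(k))\big).
\end{equation}

\begin{lemma}
\label{trivial}
A globally generated torsion-free sheaf of degree $\leq0$ is trivial. A reflexive subsheaf of $\Oo_X^r$ of degree $\geq0$ is a trivial direct summand.
\end{lemma}
\begin{proof}
Let $G$ be as in the first statement, of rank $a$. Generically independent sections give $\Oo_X^a\subset G$. The quotient is a torsion sheaf of degree $\leq0$, so it has finite length. Thus $G\subset G^{**}=\Oo_X^a$.

Let $S$ be as in the second statement, with saturation $\tilde S$. By the first statement $\Oo_X^r/\tilde S$ is trivial, so $\tilde S$ is a trivial summand. Then $\tilde S/S$ has finite length, and $S=\tilde S$ by reflexivity.
\end{proof}

Our examples are elementary transformations in the sense of Maruyama \cite{Maruyama}, of the kind used by Lazarsfeld \cite{Lazarsfeld} and Mukai on K3 surfaces. Let $C\in|L|$ be an integral curve and $F$ a torsion-free sheaf of rank one on $C$. Write $\deg_CF=\chi(F)+g(L)-1$. Let $V\subset H^0(F)$ be a subspace of dimension $r$ which generates $F$. Define a bundle $E=E(V,F)$ by
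\begin{equation}
\label{elem}
0\to E^*\to V\otimes\Oo_X\to F\to0 .
\end{equation}
It has rank $r$, determinant $L$ and $c_2(E)=\deg_CF$, and $H^0(E^*)=0$.

\begin{lemma}
\label{picone}
Suppose $\Pic(X)=\zz H$ and $L=H$. Then every $E(V,F)$ is stable. Conversely, every stable bundle of rank $r$ and determinant $H$ which contains $\Oo_X^r$ has this form.
\end{lemma}
\begin{proof}
A saturated destabilizing subsheaf of $E^*$ would have degree $\geq0$. By Lemma \ref{trivial} it would have a section, which is impossible.

Conversely, the inclusion $\Oo_X^r\subset E$ dualizes to $E^*\subset\Oo_X^r$. The cokernel $F$ is pure of dimension one. The determinant of the inclusion defines a curve in $|H|$, necessarily integral, and $F$ has rank one on this curve. Finally $\cc^r\to H^0(F)$ is injective, since $H^0(E^*)=0$ by stability.
\end{proof}

\section{The direct image on the plane}
\label{directimage}

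Choose coordinates $x_0,x_1,x_2,w_1,\ldots,w_c$ on $\pp^n$ such that $X$ does not meet $\Lambda=\{x_0=x_1=x_2=0\}$. Let $\pi:X\to\pp^2$ be the projection from $\Lambda$. Put
$$
I:=\{\alpha\in\zz^c:\ 0\leq\alpha_i<d_i\},\qquad|\alpha|:=\sum\alpha_i .
$$
The homogeneous coordinate ring of $X$ is free over $\cc[x_0,x_1,x_2]$, and its Hilbert series shows that
\begin{equation}
\label{pushO}
\pi_*\Oo_X\cong\bigoplus_{\alpha\in I}\Oo_{\pp^2}(-|\alpha|).
\end{equation}
When $c>1$, the equations of $X$ are taken to be very general in these coordinates. Write $y_+=\max(y,0)$.

\begin{proposition}
\label{key}
Let $E$ be a torsion-free sheaf of rank $r$ on $X$ with $\mu_{\max}(E)\leq\mu$. For every subsheaf $A\subset\pi_*E$ and every real number $s$,
\begin{equation}
\label{keyineq}
\deg A+s\rk A\;\leq\;r\sum_{\alpha\in I}(\mu+s-|\alpha|)_+ .
\end{equation}
\end{proposition}

Both sides are additive in filtrations, and the right side is nondecreasing in $\mu$. Intersecting $A$ with the direct image of the Harder--Narasimhan filtration, we may therefore assume that $E$ is semistable of slope $\mu$.

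Say that $X$ has {\em separated variables} if its equations have the form $f_i(x_0,x_1,x_2,w_i)$, with $f_i$ monic of degree $d_i$ in $w_i$. This is automatic when $c=1$.

\begin{lemma}
\label{separated}
Proposition \ref{key} holds for every smooth surface with separated variables.
\end{lemma}
\begin{proof}
Replacing $E$ by $E^{**}$, we may assume that it is locally free. Let $q:Y\to\pp^2$ be the normalization of $\pp^2$ in a Galois closure of the function field of $X$. It is finite, and it is flat because a normal surface is Cohen--Macaulay. Put $\Oo_Y(1)=q^*\Oo_{\pp^2}(1)$.

Each embedding of $\cc(X)$ into $\cc(Y)$ over $\cc(\pp^2)$ defines a finite surjection $Y\to X$. These embeddings correspond to the $d$ points of the geometric generic fiber of $\pi$, hence to the choices of one root of each $f_i$. Thus over $Y$ there are factorizations
$$
f_i=\prod_{j=0}^{d_i-1}(w_i-\lambda_{ij}),\qquad\lambda_{ij}\in H^0(\Oo_Y(1)),
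$$
and for each $\alpha\in I$ there is a finite surjection $p_\alpha:Y\to X$ over $\pp^2$ with $p_\alpha^*w_i=\lambda_{i\alpha_i}$.

Let $Z=X\times_{\pp^2}Y$, and let $\Gamma_\alpha\subset Z$ be the graph of $p_\alpha$. Consider the polynomials
$$
N_\alpha:=\prod_{i=1}^c\ \prod_{j<\alpha_i}(w_i-\lambda_{ij}).
$$
They are obtained from the monomials $w^\alpha$ by a unitriangular change of basis. So, as an $\Oo_Y$-module,
$$
\Oo_Z=\bigoplus_{\alpha\in I}N_\alpha\cdot\Oo_Y(-|\alpha|).
$$
The product $(w_i-\lambda_{i\alpha_i})N_\alpha$ vanishes in $\Oo_Z$ if $\alpha_i=d_i-1$. Otherwise it equals $N_\beta$ for some $\beta$ with $|\beta|=|\alpha|+1$. Order $I$ so that $|\alpha|$ is nonincreasing. The partial sums in the above decomposition are then ideals of $\Oo_Z$, and their successive quotients are the $\Oo_Z$-modules $\Oo_{\Gamma_\alpha}(-|\alpha|)$.

Tensor this filtration with the pull-back of $E$ to $Z$, and push forward to $Y$. We obtain a filtration of $q^*\pi_*E$ with graded pieces
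$$
(p_\alpha^*E)(-|\alpha|),\qquad\alpha\in I .
$$
Compute degrees on $Y$ with respect to $\Oo_Y(1)$ and divide them by $\deg q$. With this normalization, the piece indexed by $\alpha$ is semistable of rank $r$ and slope $\mu-|\alpha|$.

The subsheaf $q^*A$ inherits a filtration whose graded pieces are subsheaves of these, say of ranks $r_\alpha\leq r$. Therefore
$$
\deg A+s\rk A\leq\sum_{\alpha}r_\alpha(\mu+s-|\alpha|)\leq r\sum_\alpha(\mu+s-|\alpha|)_+ .\qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
It remains to treat very general complete intersections. Let $B$ be the space of equations $(f_1,\ldots,f_c)$ defining a smooth surface $X_b$ disjoint from $\Lambda$. It is an open subset of a vector space. It contains a point $b_0$ with separated variables, given by $w_i^{d_i}=g_i(x_0,x_1,x_2)$ for general forms $g_i$.

Consider triples $(b,E,A)$, where $E$ is semistable of slope $\mu$ on $X_b$ and $A\subset\pi_*E$ violates \eqref{keyineq} for some $s$. Being a violation depends only on the ranks and degrees of $E$ and $A$. Using relative Quot schemes and openness of semistability, these triples are parametrized by countably many schemes $T$ of finite type over $B$. It suffices to show that no such $T$ dominates $B$.

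Suppose one does. Take an irreducible curve in $B$ through $b_0$ whose general point is in the image of $T$, and a curve in $T$ dominating it. This gives a morphism $\operatorname{Spec}R\to B$, with $R=\cc[[z]]$, whose closed point maps to $b_0$ and whose generic point lifts to $T$. So over $K=\cc((z))$ we have a semistable sheaf $E_K$ and a subsheaf $A_K\subset\pi_*E_K$ violating \eqref{keyineq}.

Extend $E_K$ to an $R$-flat coherent sheaf $\Ee$ on $X_R$. By Langton's theorem we may replace $\Ee$ by a subsheaf, still a sheaf on $X_R$, whose special fiber $\Ee_0$ is semistable modulo a subsheaf of finite length. Put $\Aa=A_K\cap\pi_*\Ee$. Both $\Aa$ and $\pi_*\Ee/\Aa$ are $R$-flat, so $\Aa_0$ is a subsheaf of $\pi_*\Ee_0$ with the same rank and degree as $A_K$. Dividing by subsheaves of finite length changes neither ranks nor degrees. We obtain a violation of \eqref{keyineq} on $X_{b_0}$, contrary to Lemma \ref{separated}.
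\end{proof}

\section{Counting sections and co-obstructions}
\label{sections}

For real $s$ put
$$
\eta(s):=\sum_{\alpha\in I}(s+1-|\alpha|)_+ .
$$
By \eqref{pushO}, $\eta(t)=h^0(\Oo_X(t))-h^0(\Oo_X(t-1))$ for integers $t$. Since $I$ has $d$ elements,
\begin{equation}
\label{lipschitz}
\eta(s+\mu)\leq\eta(s)+d\mu\qquad\text{for }\mu\geq0 .
\end{equation}

\begin{theorem}
\label{increments}
Let $E$ be a torsion-free sheaf of rank $r$ on $X$ with $\mu_{\max}(E)\leq\mu$. For every integer $t$,
$$
h^0(E(t))-h^0(E(t-1))\leq r\,\eta(\mu+t).
$$
\end{theorem}
\begin{proof}
After twisting we may take $t=0$. Let $A\subset\pi_*E$ be the subsheaf generated by the global sections. Its restriction to a general line $D\subset\pp^2$ is a globally generated bundle, so $h^0(A|_D)=\deg A+\rk A$. Hence
$$
h^0(E)=h^0(A)\leq h^0(A(-1))+h^0(A|_D)\leq h^0(E(-1))+\deg A+\rk A .
$$
Now apply Proposition \ref{key} with $s=1$.
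\end{proof}

\begin{corollary}
\label{count}
Let $E$ be torsion-free of rank $r$, with $\mu_{\max}(E)\leq\mu$ and $0\leq\mu<1$. Then $h^0(E)\leq r+rd\mu$, and for $t\geq0$,
$$
h^0(E(t))\leq h^0(E)+r\big(h^0(\Oo_X(t))-1\big)+t\,rd\mu .
$$
In particular, if $\mu_{\max}(E)\leq0$ then $h^0(E(t))\leq r\,h^0(\Oo_X(t))$.
\end{corollary}
\begin{proof}
We have $H^0(E(-1))=0$ and $\eta(0)=1$. Sum the inequalities of Theorem \ref{increments}, using \eqref{lipschitz}.
\end{proof}

\begin{proof}[Proof of the inequalities in Theorem \ref{main}]
The bundle $E^{**}$ is stable. Therefore $\End(E^{**})$ is semistable of rank $r^2$ and slope zero, and has a one-dimensional space of sections. Every map $E\to E(k)$ extends to the double duals. By Serre duality and Corollary \ref{count},
$$
\dim\Ext^2(E,E)\leq h^0\big(\End(E^{**})(k)\big)\leq1+r^2(p_g-1).
$$
Subtracting $p_g$ gives $\dim\obs(E)\leq(p_g-1)(r^2-1)$. By \eqref{chiEE},
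$$
\dim\Ext^1(E,E)=\Delta(E)-(1+p_g)(r^2-1)+\dim\obs(E)\leq\Delta(E)-2(r^2-1).\qedhere
$$
\end{proof}

The optimality statement will follow from the construction in Section \ref{positive}.

\begin{corollary}
\label{twor}
A stable bundle of rank $r\geq2$ with trivial determinant has $c_2\geq2r$.
\end{corollary}
\begin{proof}
Stability gives $H^0(E)=H^0(E^*)=0$. By Corollary \ref{count},
$$
r(1+p_g)-c_2=\chi(E)\leq h^2(E)=h^0(E^*(k))\leq r(p_g-1).\qedhere
$$
\end{proof}

\section{Splitting off trivial summands}
\label{splitting}

The constants in this section depend on $X$ and on the integers named in each statement. They do not depend on the rank of the sheaf.

\begin{lemma}
\label{split}
Given integers $t,w,\ell\geq0$, there is a number $\rho$ with the following property. Suppose $G$ is torsion-free of degree $\leq\ell$, and fits into an exact sequence
$$
0\to\Oo_X^a\to G\to Q\to0
$$
where $Q$ is a quotient of $\Oo_X(-t)^w$. Then $G$ is the direct sum of a trivial bundle and a sheaf of rank at most $\rho$.
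\end{lemma}
\begin{proof}
Let $N$ be the kernel of $\Oo_X(-t)^w\to Q$. Its rank is at most $w$ and its degree is at least $-twd-\ell$. All its subsheaves have degree $\leq0$, so all its torsion-free quotients have degree at least $-twd-\ell$. Hence $\mu_{\max}(N^*)\leq tw+\ell$, and Corollary \ref{count} gives
$$
h^0(N^*)\leq m:=w\,h^0(\Oo_X(tw+\ell)).
$$
Since $H^1(\Oo_X(t))=0$, the space $\Ext^1(Q,\Oo_X)$ is a quotient of $H^0(N^*)$.

The extension $G$ is given by $a$ elements of this space. After a change of basis of $\Oo_X^a$, at most $m$ of them are nonzero. Each zero element splits off a copy of $\Oo_X$. We may therefore take $\rho=m+w$.
\end{proof}

\begin{lemma}
\label{generated}
Given an integer $\ell\geq0$, there is a number $\sigma=\sigma(\ell)\geq1$ such that $h^0(G)\leq\sigma$ for every globally generated torsion-free sheaf $G$ with $\deg G\leq\ell$ and $\Hom(G,\Oo_X)=0$.
\end{lemma}
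\begin{proof}
The Harder--Narasimhan factors $G_i$ of $G$ have degrees $\ell_i\geq0$ with $\sum\ell_i\leq\ell$. Their slopes lie between $0$ and $\ell$, so $H^0(G_i(-\ell-1))=0$. Summing Theorem \ref{increments} over $-\ell\leq t\leq0$ and using \eqref{lipschitz}, we get $h^0(G_i)\leq\rk G_i+(\ell+1)\ell_i$. Thus
$$
h^0(G)\leq\rk G+w,\qquad w:=\ell(\ell+1).
$$
Choose $\rk G$ generically independent sections. The quotient of $G$ by the trivial subsheaf which they span is generated by $w$ sections. Since $G$ has no trivial summand, Lemma \ref{split} with $t=0$ bounds $\rk G$, and hence $h^0(G)$.
\end{proof}

\section{The threshold in positive degree}
\label{positive}

Fix a line bundle $L$ of degree $\ell>0$, and write $g=g(L)$.

\subsection{The lower bound}

\begin{proposition}
\label{lower}
For $r$ sufficiently large, every semistable sheaf $E$ of rank $r$ and determinant $L$ has $c_2(E)\geq r+g-1$. If equality holds, then $E$ contains $\Oo_X^r$.
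\end{proposition}
\begin{proof}
Suppose $c_2(E)\leq r+g-1$. Then $h^0(E(k))\geq rp_g$ by \eqref{basic}. We show that $h^0(E(k))=rp_g$ and that $\Oo_X^r\subset E$. In view of \eqref{basic}, this proves both assertions.

Take $r>\ell$. The slope $\mu$ of $E$ then satisfies $0<\mu<1$ and $rd\mu=\ell$. Corollary \ref{count} gives
\begin{equation}
\label{squeeze}
rp_g\leq h^0(E(k))\leq h^0(E)+r(p_g-1)+k\ell .
\end{equation}
Let $a$ be the rank of the subsheaf generated by $H^0(E)$. Applying Corollary \ref{count} to this subsheaf gives $h^0(E)\leq a+\ell$. It follows from \eqref{squeeze} that $r-a\leq(k+1)\ell$, and that
$$
h^0(E(k))-ap_g\leq(r-a)(p_g-1)+(k+1)\ell\leq w:=(k+1)\ell p_g .
$$

Choose a subsheaf $\Oo_X^a\subset E$. It accounts for $ap_g$ independent sections of $E(k)$. Complete these to a spanning set with $w$ more, and let $G\subset E$ be the image of the resulting map from $\Oo_X^a\oplus\Oo_X(-k)^w$. Then $H^0(G(k))=H^0(E(k))$, and $\deg G\leq\ell$ by semistability. By Lemma \ref{split}, $G$ is the sum of a trivial bundle and a sheaf of rank at most $\rho$, where $\rho$ does not depend on $r$ or $E$.

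Now take $r>\rho\ell$. A subsheaf of $E$ of rank at most $\rho$ has degree at most $\rho\ell/r<1$. Degrees are integers, so its degree is $\leq0$. Hence $\mu_{\max}(G)\leq0$, and Corollary \ref{count} gives
$$
rp_g\leq h^0(G(k))\leq h^0(G)+(p_g-1)\rk G,\qquad h^0(G)\leq\rk G\leq r .
$$
So $h^0(E(k))=rp_g$ and $h^0(G)=r$. The subsheaf generated by these $r$ sections also has $\mu_{\max}\leq0$. By the same corollary its rank is $r$, so it is $\Oo_X^r$.
\end{proof}

\subsection{Bundles at and above the threshold}

Let $C\in|L|$ be smooth and irreducible, and let $r\geq g+2$. A line bundle $F$ on $C$ with $\deg_CF\geq r+g-1$ is globally generated and has at least $r$ sections. A general subspace $V\subset H^0(F)$ of dimension $r$ generates it. Put $E=E(V,F)$. The dual of \eqref{elem} is
\begin{equation}
\label{elemdual}
0\to V^*\otimes\Oo_X\to E\to F^{-1}\otimes L|_C\to0 .
\end{equation}
Let $\sigma=\sigma(\ell)$ be as in Lemma \ref{generated}.

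\begin{lemma}
\label{subsheaves}
Suppose $r>\sigma\ell$. Then $E$ is stable. Moreover, every nonzero saturated subsheaf $S\subsetneq E$ of degree $\geq0$ contains a nonzero section belonging to $V^*$.
\end{lemma}
\begin{proof}
Let $S$ be as in the second assertion. Consider the map $S\to F^{-1}\otimes L|_C$ from \eqref{elemdual}.

If this map is zero, then $S\subset V^*\otimes\Oo_X$. By Lemma \ref{trivial}, $S$ is a trivial summand of $V^*\otimes\Oo_X$. It contains a section from $V^*$, and it does not destabilize $E$.

If the map is nonzero, its cokernel has finite length. The image $G$ of $V^*\otimes\Oo_X$ in $E/S$ then has finite colength. So $G$ is globally generated and torsion-free, $\deg G=\ell-\deg S\leq\ell$, and
$$
\Hom(G,\Oo_X)=\Hom(E/S,\Oo_X)\subset H^0(E^*)=0 .
$$
By Lemma \ref{generated}, $\rk G\leq h^0(G)\leq\sigma<r$. Thus $V^*\to H^0(G)$ has a nonzero kernel, which consists of sections of $S$. Also $\deg G\geq1$ by Lemma \ref{trivial}, so
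$$
\frac{\deg(E/S)}{\rk(E/S)}\geq\frac1\sigma>\frac\ell r .
$$
Again $S$ does not destabilize $E$. Subsheaves of negative degree cannot destabilize it either, so $E$ is stable.
\end{proof}

Since $c_2(E)=\deg_CF$ can be any integer $\geq r+g-1$, Lemma \ref{subsheaves} and Proposition \ref{lower} prove Theorem \ref{threshold}(1).

They also complete the proof of Theorem \ref{main}. For $L=H$ and $c_2=r+g-1$ we have
$$
\Delta(E)=2r(r+g-1)-(r-1)d=2r^2+O(r).
$$
Hence $\dim\Ext^1(E,E)=O(r)$, and $\dim\obs(E)=(p_g-1)r^2+O(r)$.

\subsection{The lowest moduli space}

In rank two on the very general quintic, the first nonempty moduli space is isomorphic to the surface itself \cite{MS}. In large rank it has the following description.

\begin{corollary}
Suppose $\Pic(X)=\zz H$, and put $g=g(H)$. For $r\gg0$, every stable sheaf of rank $r$ with determinant $H$ and $c_2=r+g-1$ is locally free. The moduli space $M(r,H,r+g-1)$ is irreducible of dimension $g+n$.
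\end{corollary}
\begin{proof}
If $E$ were not locally free, then $E^{**}$ would contradict Proposition \ref{lower}. By the same proposition and Lemma \ref{picone}, $E=E(V,F)$, where $F$ is torsion-free of rank one on a hyperplane section and $\chi(F)=r$.

For $r\geq g+1$, every such $F$ is globally generated and has $H^1(F)=H^1(F(k))=0$. Hence $V=H^0(F)$, and every such $F$ gives a stable bundle. By duality, $H^0({\mathcal E}xt^1(F,\Oo_X))=H^1(F(k))^*=0$. Thus $H^0(E)=V^*$, and $E$ determines $F$.

We obtain a bijective morphism to $M(r,H,r+g-1)$ from the relative compactified Jacobian over $|H|\cong\pp^n$. The latter is proper over $|H|$, with irreducible fibers of dimension $g$ by \cite{AIK}. It is therefore irreducible of dimension $g+n$.
\end{proof}

\section{Trivial determinant}
\label{zero}

The lower bound in Theorem \ref{threshold}(2) is Corollary \ref{twor}. For existence we make a second elementary transformation, in the opposite direction.

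\begin{proposition}
For $r\gg0$ and every $c_2\geq2r+K_X\cdot H$, there is a stable bundle of rank $r$ with trivial determinant and second Chern class $c_2$.
\end{proposition}
\begin{proof}
Let $C$ and $C'$ be smooth hyperplane sections, of genus $g$, meeting transversally in points $y_1,\ldots,y_d$. Choose a line bundle $F$ on $C$ of any degree $m\geq r+g-1$, and a line bundle $F'$ on $C'$ of degree $r+g-1$. Let $V\subset H^0(F)$ be general of dimension $r$, and let $V'=H^0(F')$. For large $r$, the space $V'$ has dimension $r$ and generates $F'$, and the bundle $E=E(V,F)$ satisfies Lemma \ref{subsheaves}.

For large $r$ the evaluations at the points $y_i$ are also linearly independent, both on $V$ and on $V'$. Choose bases $v_1,\ldots,v_r$ and $v'_1,\ldots,v'_r$ in which evaluation at $y_i$ is the $i$-th coordinate. By transversality, \eqref{elem} stays exact after tensoring with $F'$. Hence
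$$
\Hom(E,F')=\ker\Big(V\otimes V'\to\bigoplus_{i=1}^d(F\otimes F')|_{y_i}\Big).
$$
The tensor $u=\sum_{j\in\zz/r}v_j\otimes v'_{j+1}$ lies in this kernel. The corresponding map $u:E\to F'$ induces an isomorphism $V^*\to V'$, so it is surjective. Let $E'$ be its kernel. This is a bundle with trivial determinant, and
$$
c_2(E')=m+(r+g-1)-d .
$$
Since $2g-2=d+K_X\cdot H$, this takes every value $\geq2r+K_X\cdot H$ as $m$ varies.

Suppose $S'\subset E'$ is saturated, with $0<\rk S'<r$ and $\deg S'\geq0$. Its saturation $S$ in $E$ has degree $\geq0$, and $S'$ is the kernel of $u|_S$. By Lemma \ref{subsheaves}, $S$ contains a nonzero section from $V^*$. So $u|_S\neq0$, and $\deg S'=\deg S-d$. But $\deg S<d$ because $E$ is stable. This contradiction shows that $E'$ is stable.
\end{proof}

This completes the proof of Theorem \ref{threshold}. The two bounds in part (2) coincide on a K3 surface. We expect that in general the construction gives the right value.

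\begin{conjecture}
For $r\gg0$, the moduli space $M(r,\Oo_X,c_2)$ is empty when $c_2<2r+K_X\cdot H$.
\end{conjecture}

\section{The quintic in every rank}
\label{quinticsection}

We now prove Theorem \ref{quintic}. Here $d=5$, $k=1$, $p_g=4$ and $g(H)=6$.

We use Max Noether's theorem, in the form proved by Hartshorne for integral plane curves \cite[Theorem 2.1]{Hartshorne}. For quintics it says that a torsion-free sheaf of rank one with at least $r\geq2$ sections has degree at least $\delta_r$.

\subsection{Existence}

Let $C$ be a smooth hyperplane section and $y,y'\in C$ distinct points. The line bundles
$$
\Oo_C(H-y),\quad\Oo_C(H),\quad\Oo_C(2H-y-y'),\quad\Oo_C(2H-y),\quad\Oo_C(2H)
$$
are globally generated. They have $2,3,4,5,6$ sections and degrees $4,5,8,9,10$ respectively. For $r\geq7$, any line bundle of degree $r+5$ is globally generated and has $r$ sections. Lemma \ref{picone} gives a stable bundle with $c_2=\delta_r$ in each rank. Its subsheaves of finite colength realize all larger values of $c_2$.

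\subsection{The lower bound}

Let $E$ be stable of rank $r\geq2$ and determinant $H$. Passing to the double dual does not increase $c_2$, so assume that $E$ is locally free. If $E$ contains $\Oo_X^r$, then $c_2\geq\delta_r$ by Lemma \ref{picone} and Noether's theorem.

Otherwise the sections of $E$ generate a subsheaf of rank $a<r$. By stability, this subsheaf and its saturation have degree $\leq0$. By Lemma \ref{trivial} it is $\Oo_X^a$, and it is saturated. Put
$$
Q=E/\Oo_X^a,\qquad j=r-a\geq1 .
$$
Every nonzero torsion-free quotient of $Q$ is a quotient of $E$, so it has positive degree. As $\det Q=H$, it follows that $Q$ is stable. Also $H^0(Q)=0$ and $c_2(Q)=c_2$.

Write $h^0(Q(1))=4j+\epsilon$. Then $h^0(E(1))=4r+\epsilon$, and \eqref{basic} reads
$$
c_2\geq r+5-\epsilon .
$$
Since $\delta_r\leq r+5$, we may assume $\epsilon\geq1$. On the other hand, Theorem \ref{increments} gives
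$$
h^0(Q(1))\leq j\,\eta(1+1/j)=3j+3 .
$$
Hence $(j,\epsilon)$ is one of $(1,2)$, $(1,1)$ and $(2,1)$. Write $h_P$ for the Hilbert function of a finite subscheme $P\subset X$, and $J_P$ for its ideal sheaf.

In the case $(1,2)$ we have $Q=J_P(1)$ with $h_P(1)=h_P(2)=4$. Then $P$ has length $4$, and $\Ext^1(Q,\Oo_X)=H^1(J_P(2))^*=0$. Since $a\geq1$, the bundle $E$ would split, which is impossible.

So $\epsilon=1$ and $c_2\geq r+4$. We claim that $c_2\leq10$. The claim gives $r\leq6$, and then $\delta_r\leq r+4\leq c_2$, which finishes the proof.

Let $Q'\subset Q$ be such that $Q'(1)$ is the subsheaf generated by the sections of $Q(1)$. It has more than $4j$ sections, so $\mu_{\max}(Q')>0$ by Corollary \ref{count}. Any subsheaf of $Q$ of positive degree has finite colength. Hence $Q(1)$ is globally generated outside a finite set.

If $j=1$, then $Q=J_P(1)$, where $P$ has length $c_2$, and
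$$
h_P(1)=4,\qquad h_P(2)=5 .
$$
If $j=2$, a general section of $Q(1)$ has finitely many zeros, and gives
$$
0\to\Oo_X\to Q(1)\to J_P(3)\to0 .
$$
Here $P$ has length $c_2+10$. From $h^0(Q)=0$ and $h^0(Q(1))=9$ we get
$$
h_P(2)=10,\qquad h_P(3)=12 .
$$

In both cases put $m=j+1$. The sheaf $J_P(m)$ is generated outside a finite set, and it has more than two sections. Therefore $P$ is a proper subscheme of a complete intersection of type $(m,m,5)$ in $\pp^3$. By the Cayley--Bacharach theorem \cite{EGH}, $P$ imposes independent conditions on forms of degree $m+m+5-4=2m+1$.

The first difference of $h_P$ is the Hilbert function of a standard graded Artinian algebra. In degree $m$ its value is $j\leq m$. By Macaulay's growth theorem, its values in all higher degrees are at most $j$. So the length of $P$ is
$$
h_P(2m+1)\leq h_P(m)+j(m+1).
$$
The right side is $8$ for $j=1$ and $20$ for $j=2$. In either case $c_2\leq10$. This proves the claim and Theorem \ref{quintic}.

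\section{An estimate for fractional slopes}
\label{fractional}

Theorem \ref{main} is optimal near integral slopes. At other slopes, Proposition \ref{key} gives a further inequality, which becomes the stronger one when $d$ is large. The hypothesis $p_g>0$ was not used in Section \ref{directimage}, and it is not needed here.

\begin{theorem}
\label{fractionalthm}
Let $E$ be a semistable sheaf of rank $r$ and slope $\mu\in[0,1]$ on $X$. Then
$$
\frac{\ch_2(E)}{rd}\leq\mu^2-\frac\mu2 .
$$
\end{theorem}
\begin{proof}
Let $f$ be the convex piecewise linear function given by
$$
f(x)=\frac{i^2}2+\Big(i+\mu-\frac12\Big)(x-i)\qquad\text{for }x\in[i+\mu-1,\,i+\mu],\quad i\in\zz .
$$
The function $f(x)-x^2/2$ has period $1$. It vanishes at the integers, and it equals $-\mu(1-\mu)/2$ on $\mu+\zz$.

We first check that a stable sheaf $G$ of slope $x$ on $\pp^2$ satisfies $\ch_2(G)/\rk G\leq f(x)$. We may assume that $G$ is locally free and $\mu-1\leq x\leq\mu$. Equality holds for line bundles. Otherwise, one of $G$ and $G^*$ has slope $-|x|$, and for that bundle $H^0=H^2=0$. Riemann--Roch gives $\ch_2(G)/\rk G\leq\frac32|x|-1$. The required inequality
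$$
\tfrac32|x|-1\leq(\mu-\tfrac12)x
$$
need only be checked at the two ends of the interval. There it reduces to $\mu^2\geq0$ and $(1-\mu)^2\geq0$.

Refine the Harder--Narasimhan filtration of $\pi_*E$ to one with stable torsion-free factors, of ranks $r_j$ and slopes $x_j$. Proposition \ref{key}, applied to its steps, says that for every $s$,
$$
\sum_jr_j(x_j+s)_+\leq r\sum_\alpha(\mu-|\alpha|+s)_+ .
$$
We also have $\sum r_j=rd$ and $\sum r_jx_j=r\sum(\mu-|\alpha|)$. On a bounded interval, $f$ is an affine function plus a nonnegative combination of functions $(x+s)_+$. Hence
$$
\ch_2(\pi_*E)\leq\sum_jr_jf(x_j)\leq r\sum_\alpha f(\mu-|\alpha|)=\frac r2\sum_\alpha(\mu-|\alpha|)^2-\frac{rd}2\,\mu(1-\mu).
$$

Let $P_X$ be the Hilbert polynomial of $\Oo_X$. Computing $\chi(E)-rP_X(\mu)$ by Riemann--Roch, first on $X$ and then on $\pp^2$ using \eqref{pushO}, gives
$$
\ch_2(E)-\frac{rd}2\mu^2=\ch_2(\pi_*E)-\frac r2\sum_\alpha(\mu-|\alpha|)^2 .
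$$
The theorem follows.
\end{proof}

Koseki's upper bound \cite{Koseki} for the same quantity is $\frac13\mu^2-\frac1{12}\mu$ for $\mu\leq\frac12$, and $\frac13\mu^2+\frac5{12}\mu-\frac14$ for $\mu\geq\frac12$. The bound of Theorem \ref{fractionalthm} is strictly smaller for all $0<\mu<1$.

\begin{corollary}
Let $W$ be a smooth hypersurface, or a very general complete intersection, of dimension $m\geq2$ over $\cc$. Every semistable sheaf $E$ of rank $r$ on $W$ with $\mu=c_1(E)H^{m-1}/(rH^m)\in[0,1]$ satisfies
$$
\ch_2(E)H^{m-2}\leq rH^m\big(\mu^2-\tfrac\mu2\big).
$$
\end{corollary}
\begin{proof}
We use the restriction lemma of Feyzbakhsh and Li, in the form given in \cite[Lemma 3.3]{Koseki}, for hyperplane sections and the convex function $t^2-t/2$. It says that if some tilt-semistable object with slope in $[0,1]$ violates the inequality, then there is a sheaf violating it whose restriction to an irreducible hyperplane section is slope semistable.

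A counterexample on $W$ has a stable factor which is also a counterexample. Its slope lies in $(0,1)$ by Bogomolov's inequality, and it is tilt-semistable for large values of the tilting parameter. Cutting down repeatedly by very general hyperplanes gives a counterexample on a surface, contrary to Theorem \ref{fractionalthm}.
\end{proof}

\end{document}
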